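\documentclass{amsart}
\usepackage{amssymb}
\title[Global isometric realizations]{Global isometric realizations of wave fronts and of non-convex spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A05; Secondary 57R45, 35M10, 58C15.}
\keywords{wave front, Kossowski metric, cuspidal edge, Weyl problem, equation of mixed type, small divisors}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\Z}{\boldsymbol{Z}}
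\newcommand{\vect}[1]{\boldsymbol{#1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\II}{I\!I}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\begin{abstract}
Real analytic Kossowski metrics are known to be locally realizable in Euclidean $3$-space. We consider the realization of such a metric on the whole $2$-sphere by a closed wave front. Since the Gaussian curvature changes sign across a generic cuspidal edge, this leads to an equation of mixed type on a closed surface. The same difficulty arises in the Weyl problem for Riemannian metrics whose curvature changes sign.

We solve both problems on sets of metrics of positive measure. Take a star-shaped surface, or a wave front whose Gauss map is a diffeomorphism. Suppose that it is infinitesimally rigid and that its asymptotic lines are quasi-periodic, with Diophantine invariants. Then its first fundamental form is a density point of the set of smoothly realizable metrics, in every transversal finite-dimensional family. No symmetry or analyticity is required of these metrics. The hypotheses hold for almost every member of natural families of surfaces of revolution.
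\end{abstract}
\maketitle

\section*{Introduction}
Unless otherwise stated, maps and tensors are of class $C^\infty$, and spaces of them carry the $C^\infty$-topology. A map $f$ of a $2$-manifold into $\R^3$ is a \emph{wave front} if it has a unit normal field $\nu$ for which $(f,\nu)$ is an immersion. Its fundamental forms are the symmetric products $df\cdot df$ and $\II:=-df\cdot d\nu$. A \emph{cuspidal edge} is a germ right-left equivalent to $(x^2,x^3,\theta)$. When the singular points of $f$ are non-degenerate, $df\cdot df$ belongs to the class of \emph{Kossowski metrics}. We follow the terminology of Honda, Naokawa, Umehara and Yamada \cite{HNUY}, who extended Kossowski's converse as follows.

\begin{fact}[\cite{K,HNUY}]
Near each of its semi-definite points, a real analytic Kossowski metric is induced by a real analytic frontal. If the point is non-parabolic, the frontal can be taken to be a wave front.
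\end{fact}

This rests on the Cauchy--Kowalevski theorem. That method also applies along a closed singular curve \cite{knot}, but it does not produce closed surfaces. The model for a global statement is the solution of the Weyl problem.

\begin{fact}[Nirenberg \cite{N}, Pogorelov \cite{P}]
A Riemannian metric of positive curvature on $S^2$ is induced by an embedding into $\R^3$.
\end{fact}

Here the equation is elliptic. Across a non-parabolic cuspidal edge, on the other hand, the curvature changes sign. So the global problem for Kossowski metrics is of mixed type, as is the Weyl problem for non-convex surfaces. For Riemannian metrics whose curvature changes sign, local realizations exist if the change is clean \cite{Lin}, although a general smooth metric need not have any \cite{O}. Perturbations of the standard torus were studied by Han and Lin \cite{HL}; see \cite{HH} for the earlier literature. Recent work on non-convex closed surfaces, such as \cite{GQRZ,Sp}, deals with rigidity. We know of no existence theorem on a closed surface which covers a set of sign-changing metrics of positive measure. Our aim is to prove one, for wave fronts and for embeddings at the same time.

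Let $\vect e:S^2\to\R^3$ be the inclusion and $g_{S^2}$ the round metric. For a function $u$ on $S^2$, put
\[
 W_u:=\nabla^2u+u\,g_{S^2},\qquad f^H_u:=\nabla u+u\vect e,\qquad
 f^S_u:=\vect e/u\quad(\text{if } u>0).
\]
We say that $f$ is of \emph{type H} (resp.\ \emph{type S}) if it is a reparametrization of some $f_u^H$ (resp.\ $f^S_u$). The maps of type H are the wave fronts whose Gauss map is a diffeomorphism, called hedgehogs in \cite{LLR}. The maps of type S are the embeddings that are strictly star-shaped about the origin. In both cases, $\II$ is a nowhere vanishing multiple of $W_u$.

\begin{definition}\label{def:int}
A map $f$ of type H or S is \emph{integrable} if $\II$ is definite outside a union $A=A_1\cup\dots\cup A_r$ of disjoint closed annuli with the following property. Near $A_i$ there are oriented coordinates $(x,\theta)$, $\theta\in\R/2\pi\Z$, such that $A_i=\{|x|\le1\}$, and $\II$ is on $A_i$ a nowhere vanishing multiple of
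\[
 \omega_i^2\,d\theta^2-m\,dx^2\qquad(m:=1-x^2)
\]
for a constant $\omega_i>0$.
\end{definition}

The curvature is then negative inside $A$ and positive outside. The boundary $\partial A$ consists of cuspidal edges in type H, and of parabolic points in type S. An asymptotic line reaches $\partial A$ in a cusp and comes back along the other family. Each round trip increases $\theta$ by $\pi/\omega_i$. The surface itself need not have any symmetry.

In type S, let $\F$ be the space of all maps $S^2\to\R^3$, and $\cS$ that of all symmetric $2$-tensors. In type H, let $\F$ consist of the maps with $f_x=0$ on $\partial A$, and $\cS$ of the symmetric tensors, written $E\,d\theta^2+2F\,d\theta\,dx+G\,dx^2$ near $A$, such that
\[
 F=G=E_x=G_x=0\quad\text{on }\partial A.
\]
These are Kossowski's admissibility conditions (cf.\ \cite[Section 1]{HNUY}). Thus the elements of $\cS$ near $df\cdot df$ are exactly the nearby Kossowski metrics with the same semi-definite set and null directions. Fixing these two data only normalizes the parametrization.

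\begin{definition}\label{def:stable}
An integrable $f$ is \emph{stable in measure} if there are non-zero continuous linear functionals $\rho_1,\dots,\rho_r$ on $\cS$ for which the following holds. Let $g_t$ be a smooth curve in $\cS$ with $g_0=df\cdot df$ and $\rho_i(\dot g_0)\ne0$ for all $i$. Let $\epsilon>0$, and let $\mathcal U$ be a neighborhood of $f$ in $\F$. Then, for each sufficiently small $\ell>0$ and all $h$ in a neighborhood of $0\in\cS$ depending on $\ell$, the metric $g_t+h$ is induced by an element of $\mathcal U$ for all $t\in[-\ell,\ell]$ outside a set of measure at most $\epsilon\ell$.
\end{definition}

\begin{introtheorem}\label{thm:A}
Let $u$ be a function on $S^2$ depending only on the polar angle $\varphi$, and let $R_1:=u''+u$ and $R_2:=u'\cot\varphi+u$ be the eigenvalues of $W_u$. For almost every $a>-\min R_2$,
\begin{enumerate}
\item the closed wave front $f^H_{u+a}$ is integrable and stable in measure, and
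\item so is the embedding $f^S_{u+a}$, provided that $u+a>0$.
\end{enumerate}
\end{introtheorem}

These surfaces have regions of negative curvature when $a<-\min R_1$.

\begin{example}\label{ex}
If $u=-\cos2\varphi$, then $R_1=3\cos2\varphi$ and $R_2=2+\cos2\varphi$. For $1<a<3$, the front $f^H_{u+a}$ has two circles of cuspidal edges, and $f^S_{u+a}$ is a peanut-shaped sphere.
\end{example}

Theorem \ref{thm:A} follows from a criterion in which symmetry plays no part. Besides $\omega_i$, each annulus carries a second real number $c_i$ (cf.\ \eqref{eq:c}). We call $f$ \emph{Diophantine} if, for some $\gamma>0$ and $n_0$, the numbers
\begin{equation}\label{eq:div}
 n(l\omega_i-n),\qquad n(l\omega_i-n)+c_i\qquad(1\le i\le r,\ \ l,n\in\Z,\ \ n\ge n_0)
\end{equation}
have absolute value at least $\gamma n^{-1/10}$. Almost all $(\omega_i,c_i)$ satisfy this. We call $f$ \emph{infinitesimally rigid} if every $\tau\in\F$ with $df\cdot d\tau=0$ is an infinitesimal rigid motion.

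\begin{introtheorem}\label{thm:B}
Let $f$ be of type H or S. If $f$ is integrable, Diophantine and infinitesimally rigid, then it is stable in measure.
\end{introtheorem}

A universally measurable subset of $\cS$ is \emph{shy} if all its translates are null for some Borel probability measure. This is the usual substitute for ``measure zero'' in infinite dimensions \cite{HSY}.

\begin{introcorollary}\label{cor:C}
Let $f$ be as in Theorem \ref{thm:A} or \ref{thm:B}, and let $\mathcal X\subset\cS$ be the set of metrics induced by the elements of an open neighborhood of $f$ in $\F$.
\begin{enumerate}
\item Let $g_t$ $(t\in\R^k)$ be a smooth family in $\cS$ with $g_0=df\cdot df$, which is tangent at $t=0$ to none of the hyperplanes $\ker\rho_i$. Then $\{t\,;\,g_t\in\mathcal X\}$ has Lebesgue density one at $0$.
\item $\mathcal X$ is not shy.
\end{enumerate}
In particular, the Riemannian metrics on $S^2$ with sign-changing curvature which have a smooth isometric embedding into $\R^3$ do not form a shy set.
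\end{introcorollary}

\begin{remark}
These results are perturbative, and they leave an exceptional set of parameters. We do not decide whether the exceptional metrics are realizable (see Section \ref{sec5}). The linearized problem can certainly degenerate: Cohn-Vossen \cite{CV} found spheres of revolution that are not infinitesimally rigid.
\end{remark}

The idea of the proof is to construct the surface together with the coordinates of Definition \ref{def:int}. In these coordinates, the Fourier modes of the linearized operator are harmonic oscillators up to a bounded perturbation, and \eqref{eq:div} lists the small divisors. Several ingredients come from other problems. The role of circle maps in hyperbolic boundary problems goes back to John \cite{J} and Arnold \cite{Ar}. The separation of singular sites is due to Craig and Wayne \cite{CW}. Characteristics were straightened inside a Nash--Moser scheme by Iooss, Plotnikov and Toland \cite{IPT}, and approximate inverses are due to Zehnder \cite{Ze}.

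Section \ref{sec1} reduces the linearized problem to a scalar equation. Section \ref{sec2} treats the equation for the coordinates, and Section \ref{sec3} inverts the scalar operator. The main results are proved in Section \ref{sec4}. Section \ref{sec5} lists some questions.

\section{The linearized problem}\label{sec1}
We fix an integrable map $f_*$, together with $A$ and the coordinates $(x,\theta)$. In type H, every $f\in\F$ satisfies $f_x=m\hat f$ near $\partial A$ with $\hat f$ smooth. Since $df^H_u=W_u$ and $\det W_u$ vanishes simply on $\partial A$, the vectors $f_\theta,\hat f$ are independent for $f$ near $f_*$. They determine $\nu$. So such an $f$ is again of type H, and has cuspidal edges along $\partial A$ by the criterion recalled in \cite[Introduction]{HNUY}. Note also that $df\cdot d\tau\in\cS$ for $f,\tau\in\F$.

We write $\|\ \|_k$ for the $C^k$-norm and use the term \emph{smooth tame} as in \cite[Part~II]{Ha}. Nonlinear differential operators, composition with a diffeomorphism or its inverse, integration and the Green operator of $S^2$ are smooth tame. So are division by $m$ and Seeley's extension operator \cite{Se}. Apart from the two inverses in Propositions \ref{prop:C} and \ref{prop:M}, all our maps are built from these. A smooth tame family $T_z$ of linear maps satisfies
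\begin{equation}\label{eq:tame}
 \|T_ze\|_k\le C_k\bigl(\|e\|_{k+\sigma}+\|z\|_{k+\sigma}\|e\|_\sigma\bigr)\qquad(k\ge0)
\end{equation}
for $z$ in a $C^\sigma$-neighborhood of the base point, and its derivatives in $z$ satisfy analogous estimates. The positive integer $\sigma$ is independent of $k$, and will be enlarged finitely many times.

\subsection{Reduction to a scalar equation}
For $\R^3$-valued $1$-forms, we set
\[
 [\alpha,\beta](X,Y):=\alpha(X)\times\beta(Y)-\alpha(Y)\times\beta(X).
\]
This is symmetric in $\alpha,\beta$. The component of $[\eta,df]$ orthogonal to $\nu$ is $(\nu\cdot\eta)\wedge(\nu\times df)$.

\begin{lemma}\label{lem:beta}
Let $f\in\F$ be near $f_*$, and let $h\in\cS$. There are a unique $\R^3$-valued $1$-form $\beta$ and a unique $1$-form $\mu$ on $S^2$ such that
\[
 \nu\cdot\beta=0,\qquad df(X)\cdot\beta(Y)=\tfrac12h(X,Y),\qquad
 d\beta-\mu\wedge(\nu\times df)\parallel\nu.
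\]
In type H, $\beta(\partial_x)=0$ on $\partial A$.
\end{lemma}
\begin{proof}
This is clear where $f$ is an immersion. Near a singular circle, put $\beta_1:=\beta(\partial_x)$ and $\beta_2:=\beta(\partial_\theta)$. If $E,F,G$ are the coefficients of $h$, the second condition reads
\[
 2f_\theta\cdot\beta_2=E,\quad 2\hat f\cdot\beta_2=F/m,\quad
 2f_\theta\cdot\beta_1=F,\quad 2\hat f\cdot\beta_1=G/m.
\]
So $\beta$ is smooth, and $\beta_1=0$ on $\partial A$. The value of $\mu\wedge(\nu\times df)$ on $(\partial_x,\partial_\theta)$ is $\mu(\partial_x)\,\nu\times f_\theta-m\,\mu(\partial_\theta)\,\nu\times\hat f$. Hence a smooth $\mu$ exists if $f_\theta\cdot d\beta$ vanishes on $\partial A$. There we have
\[
 f_\theta\cdot(\partial_x\beta_2-\partial_\theta\beta_1)
 =E_x/2-f_{x\theta}\cdot\beta_2-f_\theta\cdot\partial_\theta\beta_1=0.\qedhere
\]
\end{proof}

We now adapt the classical rotation and translation fields of an infinitesimal bending. Let $w$ be a function on $S^2$.

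In type H, define $y:S^2\to\R^3$ by $y\cdot\nu=w$ and $y\cdot d\nu=dw+\mu$. Then $\nu\cdot dy=-\mu$, so there is a $2$-form $\Theta$ with
\begin{equation}\label{eq:H}
 d\beta+[dy,df]=\Theta\,\nu.
\end{equation}

In type S, we have $f\cdot\nu\neq0$. Define $q:S^2\to\R^3$ by $q\cdot f=w$ and $q\cdot df=dw-f\cdot\beta$. Then $f\cdot(dq-\beta)=0$, so there is a unique $\eta$ with $dq=\beta+f\times\eta$ and $\nu\cdot\eta=-\mu$. Differentiation gives $(d\beta+[\eta,df])+f\times d\eta=0$. The first term is parallel to $\nu$ and the second is orthogonal to $f$. So both vanish, that is,
\begin{equation}\label{eq:S}
 d\beta+[\eta,df]=0,\qquad d\eta=\Theta\,f
\end{equation}
for a $2$-form $\Theta$.

In both cases $\Theta=L_fw-J_fh$, with linear operators $L_f$ and $J_f$. Put $\vect n:=\nu$ in type H and $\vect n:=f$ in type S. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
 \int_{S^2}\Theta\,\vect n=0.
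\end{equation}

To compute $L_f$, let $h=0$, let $dS$ be the round area form, and set $D(w,u):=\tr W_w\tr W_u-\tr(W_wW_u)$. Then $[df^H_w,df^H_u]=D(w,u)\,\vect e\,dS$. If $f=f^H_u$, then $y=f^H_w$. If $f=f^S_u$, then $q=f^H_{uw}$ and $\eta=dq\times f^H_u$, because $f^H_u\parallel\nu$ and $f^H_u\cdot f=1$. Thus
\begin{equation}\label{eq:L}
 L_{f^H_u}w=D(w,u)\,dS,\qquad L_{f^S_u}w=-u\,D(uw,u)\,dS.
\end{equation}
The cofactor tensor of $W_u$ is divergence-free. So $L_f$ is formally symmetric, and locally
\[
 L_fw=\bigl(-\partial_i(p^{ij}\partial_jw)+V_0w\bigr)\,dx^1\wedge dx^2.
\]
The \emph{principal coefficient} $p_f=(p^{ij})$ is a tensor density, and a nowhere vanishing multiple of the cofactor of $\II$. For $f_*$, the form $\II$ has the same sign on both sides of each $A_i$. Changing the sign of $\Theta$ if necessary, we assume that $p_{f_*}$ is positive definite outside $A$. Finally, we set
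\[
 \cL_fw:=L_fw+\Bigl(\vect n\cdot\int_{S^2}w\,\vect n\,dS\Bigr)dS.
\]

\begin{proposition}\label{prop:red}
There are smooth tame families of linear maps $T_f$, with values in $\F$, and $Q_f$ such that
\[
 2\,df\cdot d\bigl(T_f(w,h)\bigr)-h=Q_f(\cL_fw-J_fh).
\]
Moreover, the following are equivalent: $f$ is infinitesimally rigid; the kernel of $L_f$ is $\{\vect n\cdot\vect a\,;\,\vect a\in\R^3\}$; $\cL_f$ is injective.
\end{proposition}
\begin{proof}
By \eqref{eq:stokes}, integrating $\cL_fw-J_fh$ against $\vect n$ determines $\int w\vect n\,dS$. So $\Theta$ is a linear function of $\cL_fw-J_fh$.

The Hodge decomposition writes each $1$-form on $S^2$ as $\alpha=d(\Pi\alpha)+\Pi'(d\alpha)$, with fixed operators $\Pi,\Pi'$. In type S, put $y:=\Pi\eta$. In both cases, $\alpha:=\beta+y\times df$ satisfies $2\,df\cdot\alpha=h$, and $d\alpha$ is a linear function of $\Theta$ by \eqref{eq:H} and \eqref{eq:S}.

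Let $\pi_\F$ be the following projection onto $\F$. In type S it is the identity. In type H it subtracts $\chi(x)(x\mp1)\tau_x(\pm1,\theta)$ from a map $\tau$ at each singular circle, where $\chi$ is a cut-off equal to $1$ near that circle. We set $T_f(w,h):=\pi_\F\Pi\alpha$. In type H, $\alpha(\partial_x)=0$ on $\partial A$, so that $(\Pi\alpha)_x=-(\Pi'd\alpha)(\partial_x)$ there. Hence $d(T_f(w,h))-\alpha$ is a linear function of $d\alpha$. This proves the first assertion.

Let $\tau\in\F$ satisfy $df\cdot d\tau=0$. Then $d\tau=y\times df$ for a unique smooth $y$. Near a singular circle, this holds because the linear map $(f_\theta,\hat f)\mapsto(\tau_\theta,\tau_x/m)$ is skew. We get $[dy,df]=0$, and hence $\nu\cdot dy=0$. In type H, $y$ is the field attached to $w=y\cdot\nu$ and $h=0$. In type S, $q=\tau+f\times y$ and $\eta=dy$ are attached to $w=f\cdot\tau$. In either case $L_fw=0$. Conversely, a solution of $L_fw=0$ gives a closed form $y\times df$, and so such a $\tau$. The field $y$ is constant exactly when $w=\vect n\cdot\vect a$. Finally, by \eqref{eq:stokes}, $\ker\cL_f$ is the orthogonal complement of these functions in $\ker L_f$.
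\end{proof}

\subsection{The second invariant}
We set
\[
 P_\omega:=-\omega^2\partial_x^2+m\,\partial_\theta^2,
\]
and denote its principal coefficient by $p_\omega$. By Definition \ref{def:int}, there is a unique function $\kappa_*$ on $A$ with $e^{2\kappa_*}p_{f_*}=p_{\omega_i}$ on $A_i$. By symmetry, $e^{\kappa_*}L_{f_*}(e^{\kappa_*}w)=(P_{\omega_i}w+Vw)\,dx\wedge d\theta$ on $A_i$ for a function $V$. The number used in \eqref{eq:div} is
\begin{equation}\label{eq:c}
 c_i:=\frac1{2\pi^2}\int_{A_i}\frac{V}{\sqrt{1-x^2}}\,dx\,d\theta.
\end{equation}

\section{Normalization of the asymptotic lines}\label{sec2}
Our unknown is a quadruple $z=(f,Y,\kappa,\omega)$. Here $f:S^2\to\R^3$, $Y$ is a vector field on $A$ (not necessarily tangent to $\partial A$), $\kappa$ is a function on $A$, and $\omega\in\R^r$. In all formulas, $f$ stands for $\pi_\F f$. The base point is $z_*=(f_*,0,\kappa_*,\omega_*)$, where $\omega_*$ lists the constants of $f_*$. Objects on $A$ are extended to $S^2$ by a fixed Seeley operator, with support in the coordinate annuli.

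For $z$ near $z_*$, the formula $\Psi:=\mathrm{id}+Y$ in the coordinates $(x,\theta)$ defines a diffeomorphism of $S^2$. We set
\[
 \Gamma(z):=\bigl(e^{2\kappa}\Psi^*p_f\bigr)\big|_A-p_\omega,\qquad
 \Phi(z):=\bigl(df\cdot df,\ \Gamma(z)\bigr),
\]
where $p_\omega$ means $p_{\omega_i}$ on $A_i$. Then $\Gamma(z_*)=0$. Given $g\in\cS$, we shall solve $\Phi(z)=(g,0)$.

For a variation $(\tau,\dot Y,\dot\kappa,\dot\omega)$ of $z$, put $X:=(d\Psi)^{-1}\dot Y$ and $\phi:=2(\dot\kappa-X\kappa)$. The variation of $\Gamma$ is
\begin{gather}\label{eq:dGamma}
 \partial_f\Gamma(\tau)+\cC_\omega(X,\phi,\dot\omega)+(\Lie_X+\phi)\Gamma(z),\\
 \cC_\omega(X,\phi,\dot\omega):=(\Lie_X+\phi)p_\omega-\dot\omega\,\partial_\omega p_\omega.\notag
\end{gather}
To invert $\cC_\omega$, we need an elementary lemma, which is also used in Section \ref{sec3}.

\begin{lemma}\label{lem:ode}
{\rm(1)} If $\xi\in C^\infty([-1,1])$ satisfies $m\xi'-x\xi=ma+b$, then $\|\xi\|_{j+1}\le C_j(\|a\|_j+\|b\|_{j+1})$.

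{\rm(2)} Let $b\in C^\infty(\R)$ be constant for $|x|\ge2$, with $\int_{-1}^1b\,m^{-1/2}dx=0$. Then $m\xi'-x\xi=b$ has a smooth solution on $\R$ with $\|\xi\|_3\le C\|b\|_3$.
\end{lemma}
\begin{proof}
For $x<1$, use the variable $s=1+x$ and put $\tilde\xi=\sqrt{1-x}\,\xi$, $\tilde a=\sqrt{1-x}\,a$, $\tilde b=b/\sqrt{1-x}$. The equation becomes $s\tilde\xi'+\tilde\xi/2=s\tilde a+\tilde b$. Its only solution bounded near $s=0$ is
\[
 \tilde\xi(s)=s\int_0^1\lambda^{1/2}\tilde a(\lambda s)\,d\lambda+\int_0^1\lambda^{-1/2}\tilde b(\lambda s)\,d\lambda.
\]
The first term has derivative $\tilde a(s)-\frac12\int_0^1\lambda^{1/2}\tilde a(\lambda s)\,d\lambda$. This proves (1) on $[-1,0]$, and $[0,1]$ is symmetric. In (2), the solutions constructed from the two ends agree on $(-1,1)$, since $(\sqrt m\,\xi)'=b/\sqrt m$ there. For $|x|\ge2$, the bound follows from $(\sqrt{-m}\,\xi)'=-b/\sqrt{-m}$.
\end{proof}

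We work on one annulus and write $X=X^1\partial_x+X^2\partial_\theta$. Let $\langle\ \rangle$ denote the weighted mean in \eqref{eq:c}.

\begin{proposition}\label{prop:C}
Suppose that $|l\omega-n|\ge\gamma' n^{-5/4}$ for all $n\ge1$ and $l\in\Z$. Then $\cC_\omega(X,\phi,\dot\omega)=\varrho$ has, for each symmetric tensor density $\varrho$, a unique solution with $\langle X^2\rangle=0$, and
\[
 \|(X,\phi,\dot\omega)\|_k\le C_k\|\varrho\|_{k+\sigma}.
\]
The constants depend only on $\gamma'$ and on positive bounds for $\omega$. If $\varrho$ is definite, then $\dot\omega\ne0$.
\end{proposition}
\begin{proof}
The $xx$-component of the equation determines $\phi$. After $\phi$ is eliminated, the other two are
\begin{equation}\label{eq:X}
 mX^1_\theta-\omega^2X^2_x=\varrho_1,\qquad
 mX^2_\theta-mX^1_x+xX^1-m\dot\omega/\omega=\varrho_2,
\end{equation}
where $\varrho_1=\varrho^{x\theta}$ and $2\varrho_2=\varrho^{\theta\theta}+m\varrho^{xx}/\omega^2$. Put $x=\sin\psi$. Decompose a smooth function $Z$ on the $(\psi,\theta)$-torus into even and odd parts under $\psi\mapsto\pi-\psi$. By Whitney's theorem that a smooth even function is a smooth function of the square \cite{Wh}, we can write uniquely $Z=\omega X^2+X^1\cos\psi$, with $X$ smooth on the annulus. The system \eqref{eq:X} is equivalent to
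\[
 Z_\theta\cos^2\psi-\omega Z_\psi=\omega\varrho_2+\varrho_1\cos\psi+\dot\omega\cos^2\psi.
\]
In the variables $\psi$ and $\theta'=\theta+(\sin2\psi)/4\omega$, the left-hand side is $Z_{\theta'}/2-\omega Z_\psi$. The right-hand side has mean zero exactly when $\dot\omega=-2\omega\langle\varrho_2\rangle$, which gives the last assertion. Fourier series then give a unique $Z$ of mean zero, with a fixed loss of derivatives. Hence $\sup|\partial_\theta^jX|\le C_j\|\varrho\|_{j+\sigma}$.

We estimate the $x$-derivatives directly from \eqref{eq:X}. Apply $\partial^j_\theta$ to both equations, and use Lemma \ref{lem:ode}\,(1) for the second. The $C^{i+1}$-norm of $\partial^j_\theta X$ in $x$ is then bounded by a multiple of the $C^i$-norm of $\partial_\theta^{j+1}X$ in $x$ plus $\|\varrho\|_{i+j+1}$. Induction on $i$ completes the proof.
\end{proof}

\section{The operator of mixed type}\label{sec3}
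From now on, $f_*$ satisfies the hypotheses of Theorem \ref{thm:B}. Put $U_zw:=(e^\kappa w)\circ\Psi^{-1}$, and let $U^*_z$ be its transpose, acting on $2$-forms. The operator $U_z^*\cL_fU_z$ is symmetric, with principal coefficient $e^{2\kappa}\Psi^*p_f$. We discard the error $\Gamma=\Gamma(z)$, and define
\[
 \M_zw:=U_z^*\cL_fU_zw+\partial_i(\Gamma^{ij}\partial_jw)\,dx\wedge d\theta.
\]
This symmetric operator has principal coefficient $p_\omega$ on $A$. Near each $A_i$, apart from a smoothing term of rank three, it has the form
\[
 H=P_\omega+B+V,
\]
where $V$ is a function and $B$ is a second order operator whose coefficients vanish on $A_i$. We define $c_i(z)$ from this $V$ by \eqref{eq:c}. The numbers \eqref{eq:div} thus become smooth functions $\Delta(z)$, which we call the \emph{divisors} of order $n$.

The constants of $f_*$ are irrational. So, after decreasing $\gamma$, we may include the first divisors in \eqref{eq:div} for $1\le n<n_0$ as well. Let $\N$ be the set of $z$ in a small $C^\sigma$-neighborhood of $z_*$ such that
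\begin{equation}\label{eq:N}
 |\Delta(z)|\ge\tfrac14\gamma\,n^{-1/4}\qquad\text{for all divisors}.
\end{equation}

\begin{proposition}\label{prop:M}
If the neighborhood is small enough, then $\M_z$ is a bijection from smooth functions to smooth $2$-forms for each $z\in\N$, and $\M_z^{-1}$ satisfies \eqref{eq:tame} uniformly on $\N$.
\end{proposition}

\subsection{An estimate near an annulus}
On the cylinder $\R\times(\R/2\pi\Z)$, we put $\delta:=\max(|x|-1,0)$, $\Lambda:=(1-\partial_\theta^2)^{1/2}$ and
\[
 |v|_s:=\|\Lambda^sv\|_{L^2},\qquad
 \{v\}_s:=\sum_{|\alpha|\le2}|\delta^5\partial^\alpha v|_s,\qquad
 [v]_s:=|v|_s+\{v\}_s.
\]
By Taylor's formula,
\begin{equation}\label{eq:B}
 B=\sum_{|\alpha|\le2}a_\alpha\delta^5\partial^\alpha,\qquad
 |\partial_\theta^ja_\alpha|\le C_j\,\delta\,\|z\|_{j+\sigma}.
\end{equation}

\begin{lemma}\label{lem:key}
There are $b>0$ and $C$ such that, for all $z\in\N$ and all $v\in H^2$ which are smooth in $\theta$ and supported in $\{|x|\le1+b\}$,
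\begin{equation}\label{eq:key}
 [v]_0\le C\bigl(|Hv|_{1/4}+|v|_{-1/4}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
We cut $V$ off outside a fixed neighborhood of the annulus, so that it is supported in $|x|<2$.

\emph{Step 1: the elliptic side.} Let $v_n(x)$ and $G_n(x)$ be the Fourier coefficients in $\theta$ of $v$ and $G:=P_\omega v$. Then
\begin{equation}\label{eq:osc}
 -\omega^2v_n''+n^2(x^2-1)v_n=G_n.
\end{equation}
For $j\ge3/2$ and $n\neq0$, multiply by $\delta^{2j-1}\bar v_n$ and integrate. Since $x^2-1\ge2\delta$ where $\delta>0$, we obtain, with $L^2$-norms in $x$,
\[
 |n|\,\|\delta^{j-1/2}v_n'\|+n^2\|\delta^jv_n\|
 \le C\bigl(\|\delta^{j-1}G_n\|+|n|\,\|\delta^{j-3/2}v_n\|\bigr).
\]
For $n=0$, the $H^2$-norm of $v_0$ is at most $C\|G_0\|$. The cases $j=3/2$ and $j=3$ give $|\delta^3v|_{5/4}\le C(|G|_{-3/4}+|v|_{-3/4})$. The case $j=9/2$, together with \eqref{eq:osc}, gives
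\[
 \{v\}_{1/4}\le C\bigl(|\delta^3G|_{1/4}+|\delta^3v|_{5/4}+|G|_{-3/4}\bigr).
\]
Substituting $G=Hv-Bv-Vv$, we find
\[
 \{v\}_{1/4}\le C\bigl(|Hv|_{1/4}+|Bv|_{1/4}+|v|_{-3/4}\bigr),
\]
with $C$ independent of small $b$. By \eqref{eq:B}, $|Bv|_{1/4}\le Cb\{v\}_{1/4}$. We fix $b$ so small that this term is absorbed. Then
\begin{equation}\label{eq:step1}
 \{v\}_{1/4}+|(P_\omega+V)v|_{1/4}\le C\bigl(|Hv|_{1/4}+|v|_{-3/4}\bigr).
\end{equation}

\emph{Step 2: regular sites.} For $n\ne0$, the operator in \eqref{eq:osc} is a harmonic oscillator. It has an orthonormal basis of real Hermite functions $h_{nk}(x)$ $(k\ge0)$, with eigenvalues
\[
 \lambda_{nk}=|n|\bigl((2k+1)\omega-|n|\bigr).
\]
Put $e_{nk}:=(2\pi)^{-1/2}h_{nk}e^{in\theta}$. Fix a large $n_1$, and call $(n,k)$ \emph{singular} if $|n|\ge n_1$ and $|\lambda_{nk}|\le|n|^{1/2}$. Each $n$ occurs in at most one singular pair. Let $v^S$ be the projection of $v$ to the span of the singular $e_{nk}$, and $v^R:=v-v^S$. Then
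\begin{equation}\label{eq:step2}
 |v^R|_{1/4}\le C\bigl(|P_\omega v|_{-1/4}+|v|_{-1/4}\bigr)\le C\bigl(|Hv|_{1/4}+|v|_{-1/4}\bigr).
\end{equation}

\emph{Step 3: singular sites.} We first compute the diagonal entries of $V$. Let $\bar V(x)$ be the mean of $V$ in $\theta$, and $c=c_i(z)$. By Lemma \ref{lem:ode}\,(2), $\bar V-c=m\xi'-x\xi$ with $\|\xi\|_3\le C$. A solution of $h''=Qh$ satisfies $(h^2)'''=4Q(h^2)'+2Q'h^2$. We apply this to $h_{nk}$, multiply by $\xi$ and integrate. For singular $(n,k)$, the result is
\[
 (Ve_{nk},e_{nk})-c=-\frac1{n^2}\int\Bigl(\lambda_{nk}\xi'+\frac{\omega^2}4\xi'''\Bigr)h_{nk}^2\,dx=O(|n|^{-3/2}).
\]
So, if $n_1$ is large, \eqref{eq:N} implies
\begin{equation}\label{eq:diag}
 |\lambda_{nk}+(Ve_{nk},e_{nk})|\ge\tfrac18\gamma\,|n|^{-1/4}.
\end{equation}

Next, let $(n,k)$ and $(n',k')$ be distinct singular pairs with $|n'|\le|n|$. We claim that $|n-n'|\ge|n|^{2/5}/C$. We may assume that $|n-n'|<|n|/2$. Then $n,n'$ have the same sign, and
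\[
 \tfrac14\gamma\,|n-n'|^{-5/4}\le\bigl|2(k-k')\omega-(|n|-|n'|)\bigr|\le C|n|^{-1/2}
\]
by \eqref{eq:N}, which proves the claim. Since $\|V\|_4\le C$, it follows that
\[
 |(Ve_{n'k'},e_{nk})|\le C|n-n'|^{-4}\le C|n-n'|^{-2}|nn'|^{-1/4}.
\]
Thus the off-diagonal part of $V$ between singular pairs is bounded from $|\ |_{-1/4}$ to $|\ |_{1/4}$. Taking the singular components of $(P_\omega+V)v$ and using \eqref{eq:diag}, we get
\[
 |v^S|_0\le C\bigl(|(P_\omega+V)v|_{1/4}+|v^R|_{1/4}+|v|_{-1/4}\bigr).
\]
Together with \eqref{eq:step1} and \eqref{eq:step2}, this gives \eqref{eq:key}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:M}}
The estimate \eqref{eq:key} loses a quarter of a derivative, whereas commuting $H$ with an operator in $\theta$ gains a whole one. This is what makes the following argument work.

We shrink the neighborhood so that $\M_z$ is uniformly elliptic outside the sets $\{|x|\le1+b/4\}$. Let $\Omega$ be the complement of the sets $\{|x|\le1+b/3\}$. Near each annulus, take a cut-off $\chi(x)$ equal to $1$ for $|x|\le1+b/2$ and supported in $|x|<1+b$. Suppose that $\M_zw=F$, where $F$ is smooth and $w$ is a distribution, and put $v:=\chi w$.

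\emph{Regularity.} By ellipticity, $w$ is smooth on $\Omega$, so $Hv$ is smooth. The covector $dx$ is non-characteristic for $H$. Hence the Fourier transform of $v$ decreases rapidly in a cone about the axis $n=0$. It follows that $[v]_s<\infty$ for some $s$, and that $v$ is smooth if this holds for all $s$.

Suppose that $[v]_s<\infty$. Put $K_\epsilon:=\Lambda^{s+1/4}\chi_0(\epsilon\Lambda)$, where $\chi_0$ has compact support and equals $1$ near $0$. These operators commute with $P_\omega$ and $\delta^5\partial^\alpha$. Their commutators with $V$ and $a_\alpha$ have order $s-3/4$ in $\theta$, uniformly in $x$ and $\epsilon$. So \eqref{eq:key} gives
\[
 [K_\epsilon v]_0\le C\bigl(|Hv|_{s+1/2}+[v]_s\bigr).
\]
Letting $\epsilon\to0$, we get $[v]_{s+1/4}<\infty$. By induction, $w$ is smooth.

\emph{Estimates.} We write
\[
 \mathcal E_k:=\|F\|_{H^{k+1}}+\|z\|_{k+\sigma}\bigl(\|F\|_{H^1}+\|w\|_{L^2}\bigr),
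\]
noting that $\|z\|_0$ is bounded below. Interior elliptic estimates, with the usual tame estimates for products, give $\|w\|_{H^{k+2}(\Omega)}\le C_k\mathcal E_k$. Hence $\|Hv\|_{H^{k+1}}\le C_k\mathcal E_k$. We apply \eqref{eq:key} to $v$ and to $\partial_\theta^kv$. By \eqref{eq:B} and the Leibniz rule,
\[
 [v]_k\le C_k\Bigl(\mathcal E_k+[v]_{k-1/4}+\sum_{j=1}^k\|z\|_{j+\sigma}[v]_{k-j+1/4}\Bigr).
\]
By interpolation, the sum is at most
\[
 C_k\bigl(\|z\|_{1+\sigma}[v]_{k-3/4}+\|z\|_{k+1+\sigma}[v]_0\bigr).
\]
We enlarge $\sigma$, absorb the terms of intermediate order, and bound $[v]_0$ by \eqref{eq:key}. This gives $[v]_k\le C_k\mathcal E_k$.

Since $b$ is small, $H-2\partial_\theta^2$ is uniformly elliptic on the support of $v$. So $\|v\|_{H^k}\le C_k(\mathcal E_k+\|\partial^2_\theta v\|_{H^{k-2}})$ for $k\ge2$. By Young's inequality, $\|\partial_\theta^2v\|_{H^{k-2}}\le\epsilon\|v\|_{H^k}+C_{k,\epsilon}|v|_k$. Altogether,
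\begin{equation}\label{eq:apriori}
 \|w\|_{H^k}\le C_k\mathcal E_k\qquad(k\ge2).
\end{equation}

\emph{Invertibility.} We claim that, for $z\in\N$ close to $z_*$ and all smooth $w$,
\begin{equation}\label{eq:inj}
 \|w\|_{L^2}\le C\|\M_zw\|_{H^3}.
\end{equation}
Otherwise there are $z_j\to z_*$ in $\N$, in the $C^{\sigma+2}$-norm, and $w_j$ with $\|w_j\|_{L^2}=1$ and $\M_{z_j}w_j\to0$ in $H^3$. By \eqref{eq:apriori}, a subsequence converges in $L^2$ to a non-zero solution of $\M_{z_*}w=0$. This solution is smooth because $z_*\in\N$. But $\M_{z_*}=U_{z_*}^*\cL_{f_*}U_{z_*}$ is injective by Proposition \ref{prop:red}, a contradiction.

Since $\M_z$ is symmetric, \eqref{eq:inj} and the Hahn--Banach theorem give a solution $w\in H^{-3}$ of $\M_zw=F$ for each smooth $F$. It is smooth and unique. The estimate \eqref{eq:tame} follows from \eqref{eq:apriori}, \eqref{eq:inj} and the Sobolev embedding. \qed

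\section{Isometric realizations}\label{sec4}
\subsection{An approximate right inverse}
Let $z\in\N$, and let $e=(h,\varrho)$ be in the target of $\Phi$. We set
\begin{gather*}
 w:=U_z\M_z^{-1}U_z^*J_fh,\qquad \tau:=T_f(w,h),\\
 (X,\phi,\dot\omega):=\cC_\omega^{-1}\bigl(\varrho-\partial_f\Gamma(\tau)\bigr),\qquad
 R_ze:=\bigl(\tau,\ d\Psi(X),\ \phi/2+X\kappa,\ \dot\omega\bigr).
\end{gather*}
By Proposition \ref{prop:red}, \eqref{eq:dGamma} and the definition of $\M_z$, the error $d\Phi_zR_ze-e$ is bilinear in $\Gamma(z)$ and $e$. In particular, $R_{z_*}$ is an exact right inverse of $d\Phi_{z_*}$.

For maps defined on a subset $I\subset\R$, let $\|\ \|^L_k$ be the sum of the supremum and the Lipschitz constant with respect to $\|\ \|_k$. The identity
\[
 \M_z^{-1}-\M_{z'}^{-1}=\M_z^{-1}(\M_{z'}-\M_z)\M_{z'}^{-1}\qquad(z,z'\in\N),
\]
and the same identity for $\cC_\omega$, show that both inverses satisfy \eqref{eq:tame} in these norms too. All other factors of $R_z$ are smooth tame. We fix $\sigma$ larger than all the losses of derivatives that occur. Then, for $z:I\to\N$ which is $C^{2\sigma}$-close to $z_*$ with $\|z\|^L_{2\sigma}$ bounded, we have
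\begin{equation}\label{eq:NM}
\begin{gathered}
 \|R_ze\|^L_k\le C_k\bigl(\|e\|^L_{k+\sigma}+\|z\|^L_{k+\sigma}\|e\|^L_\sigma\bigr),\\
 \|d\Phi_zR_ze-e\|^L_\sigma\le C\|\Gamma(z)\|^L_{2\sigma}\|e\|^L_{2\sigma},\\
 \|\Phi(z)\|^L_k\le C_k\|z\|^L_{k+\sigma},\qquad \|d\Phi_z\zeta\|^L_\sigma\le C\|\zeta\|^L_{2\sigma},\\
 \|\Phi(z+\zeta)-\Phi(z)-d\Phi_z\zeta\|^L_\sigma\le C(\|\zeta\|^L_{2\sigma})^2.
\end{gathered}
\end{equation}
In the last line $\zeta$ is small. The constants do not depend on $I$.

For $h\in\cS$, we define $\rho_i(h)$ to be the $\omega_i$-component of $R_{z_*}(h,0)$.

\begin{lemma}
The continuous linear functionals $\rho_i$ are non-zero.
\end{lemma}
\begin{proof}
Write $f=f_*$ as $f_u^H$ or $f^S_u$, and let $\tau_0$ be the velocity of the deformation $u\mapsto u+t$. In type S, put $\tau:=\tau_0$. In type H, we have $\tau_0=\nu$, and on $\partial A$
\[
 (\nu+df(X))_x=\nu_x+X^1f_{xx}+X^2_xf_\theta.
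\]
Since $f_{xx},f_\theta$ span $\nu^\perp$ there, we can choose $X$ so that $\tau:=\nu+df(X)\in\F$.

Let $h:=2\,df\cdot d\tau$. By infinitesimal rigidity, the first component of $R_{z_*}(h,0)$ differs from $\tau$ by an infinitesimal motion. Since $\partial_tW_{u+t}=g_{S^2}$, the corresponding variation of $p_f$ is a definite tensor density, plus a Lie derivative and a multiple of $p_f$. The last two terms do not contribute to $\dot\omega$. So $\rho_i(h)\ne0$ by Proposition \ref{prop:C}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
Let $g_t$ and $\mathcal U$ be as in Definition \ref{def:stable}. We may take $\sigma$ so large that $\mathcal U$ contains a $C^\sigma$-ball about $f_*$. Since $R_{z_*}$ is a right inverse, there is a quadratic polynomial
\[
 z_0(t)=z_*+tR_{z_*}(\dot g_0,0)+t^2z''
\]
with $\Phi(z_0(t))=(g_t,0)+O(t^3)$. We first estimate the set of parameters that must be removed.

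\begin{lemma}\label{lem:measure}
Fix $C_0$, and let $\ell$ be small. Let $z$ be defined on a closed set $I\subset[-\ell,\ell]$, with $\|z-z_0\|^L_\sigma\le C_0\ell$. Then the set of $t\in I$ at which $|\Delta(z(t))|<\frac12\gamma n^{-1/4}$ for some divisor of order $n\ge N$ has measure at most
\[
 C\ell\max(N,\ell^{-10/21})^{-1/20}.
\]
\end{lemma}
\begin{proof}
We fix an annulus and one of the two kinds of divisors. Along $z$, the functions $\omega$ and $c$ are within $O(\ell)$ of their values at $z_*$. The difference quotients of $c$ are bounded, and those of $\omega$ equal $\rho_i(\dot g_0)+O(\ell)$.

Call $(n,l)$ \emph{bad} if the inequality holds for some $t$. Then $|l\omega(t)-n|\le C/n$, so $|l|\le Cn$ and $|\Delta(z(t))-\Delta(z_*)|\le Cn^2\ell$. Since $|\Delta(z_*)|\ge\gamma n^{-1/10}$, we get
\begin{equation}\label{eq:large}
 n^{21/10}\ell\ge1/C.
\end{equation}
In particular, $n$ is large and $l\ge n/C$. So the difference quotients of $\Delta(z(t))$ are at least $n^2/C$ in absolute value, and a bad pair accounts for a set of measure at most $Cn^{-9/4}$.

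We count the bad pairs with $N'\le n<2N'$. The numbers $l\omega_*-n$ lie in an interval of length $C(1/N'+N'\ell)$. By the Diophantine condition, their mutual distances are at least $(N')^{-11/10}/C$. So, by \eqref{eq:large}, there are at most
\[
 C(N')^{1/10}\bigl(1+(N')^2\ell\bigr)\le C\ell(N')^{11/5}
\]
of them. They account for measure at most $C\ell(N')^{-1/20}$. Summing over the dyadic $N'$ allowed by $n\ge N$ and \eqref{eq:large} proves the lemma.
\end{proof}

Let $h\in\cS$ satisfy $\|h\|_\sigma\le\ell^2$ and $\|h\|_{25\sigma}\le1$. Put
\[
 N_0:=\ell^{-1/(8\sigma)},\qquad N_{j+1}:=N_j^{3/2},\qquad \gamma_j:=\tfrac14\gamma(1+2^{-j}),\qquad I_{-1}:=[-\ell,\ell].
\]
Given $z_j$ on $I_{j-1}$, let $I_j$ be the set of $t\in I_{j-1}$ at which $|\Delta(z_j(t))|\ge\gamma_jn^{-1/4}$ for all divisors. On $I_j$, we define
\[
 e_j:=\Phi(z_j)-(g_t+h,0),\qquad \zeta_j:=-S_{N_j}R_{z_j}e_j,\qquad z_{j+1}:=z_j+\zeta_j.
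\]
Here $S_N$ is a standard smoothing operator, with $\|S_N\zeta\|_{k'}\le CN^{k'-k}\|\zeta\|_k$ and $\|\zeta-S_N\zeta\|_k\le CN^{k-k'}\|\zeta\|_{k'}$ for $k\le k'$. We claim that, for small $\ell$,
\begin{equation}\label{eq:ind}
 \|e_j\|^L_\sigma\le N_j^{-10\sigma},\qquad \|z_j\|^L_{26\sigma}\le N_j^{6\sigma}.
\end{equation}
For $j=0$, this holds because $\|e_0\|^L_\sigma\le C\ell^2$ and $N_0^{-10\sigma}=\ell^{5/4}$.

Assume it up to $j$, and write $N=N_j$. By \eqref{eq:NM} and interpolation,
\[
 \|R_{z_j}e_j\|^L_0\le CN^{-10\sigma},\qquad \|R_{z_j}e_j\|^L_{24\sigma}\le CN^{6\sigma},\qquad
 \|e_j\|^L_{2\sigma}\le CN^{-9\sigma}.
\]
Hence
\[
 \|\zeta_j\|^L_{2\sigma}\le CN^{-8\sigma},\qquad \|\zeta_j\|^L_{26\sigma}\le CN^{8\sigma},\qquad
 \|(1-S_N)R_{z_j}e_j\|^L_{2\sigma}\le CN^{-16\sigma}.
\]
In particular,
\begin{equation}\label{eq:close}
 \|z_{j+1}-z_0\|^L_{2\sigma}\le C\ell,
\end{equation}
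so that \eqref{eq:NM} remains applicable. The new error $e_{j+1}$ is the sum of the Taylor remainder, the smoothing error and $e_j-d\Phi_{z_j}R_{z_j}e_j$. Since $\Gamma(z_j)$ is a component of $e_j$, each of the three has norm at most $CN^{-16\sigma}$. As $N_{j+1}=N^{3/2}$, this proves \eqref{eq:ind} for $j+1$.

For every $k$, \eqref{eq:NM} gives $\|z_{j+1}\|^L_{k+2\sigma}\le C_kN_j^{2\sigma}\|z_j\|^L_{k+2\sigma}$, where $C_k$ may now depend on $h$. Hence $\|z_j\|^L_{k+2\sigma}\le C_k'N_j^{6\sigma}$, and $\|\zeta_j\|^L_k\le C_k''N_j^{6\sigma}$. Interpolating with $\|\zeta_j\|^L_0\le CN_j^{-10\sigma}$, we get $\|\zeta_j\|^L_k=O(N_j^{-2\sigma})$ for every $k$. So, for $t\in I_\infty:=\bigcap I_j$, the sequence $z_j(t)$ converges in $C^\infty$ to a solution of $\Phi(z)=(g_t+h,0)$. Its first component induces $g_t+h$, and lies in $\mathcal U$ by \eqref{eq:close}.

It remains to measure $I_\infty$. Divisors with $|l|>Cn$ are large near $z_*$ and can be ignored. In passing from $z_j$ to $z_{j+1}$, any other divisor of order $n\le N_j$ changes by at most $Cn^2N_j^{-8\sigma}\le(\gamma_j-\gamma_{j+1})n^{-1/4}$. So a point of $I_j\setminus I_{j+1}$ violates a condition of order $n>N_j$. By \eqref{eq:close} and Lemma \ref{lem:measure}, the measure of $[-\ell,\ell]\setminus I_\infty$ is at most
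\[
 C\ell\Bigl(\ell^{1/42}+\sum_{j\ge0}N_j^{-1/20}\Bigr)=o(\ell),
\]
uniformly in $h$. \qed

\subsection{Proofs of Theorem \ref{thm:A} and Corollary \ref{cor:C}}
\begin{proof}[Proof of Theorem \ref{thm:A}]
We verify the three hypotheses of Theorem \ref{thm:B}, for both types at once.

\emph{Integrability.} We have
\[
 W_{u+a}=(R_1+a)\,d\varphi^2+(R_2+a)\sin^2\varphi\,d\theta^2,\qquad R_2+a>0,
\]
and $R_1=R_2$ at the poles. By Sard's theorem, we may assume that $-a$ is a regular value of $R_1$. Then $A=\{R_1+a\le0\}$ is a finite union of annuli $\{\varphi_1\le\varphi\le\varphi_2\}$. On one of them, put $M:=-(R_1+a)/\bigl((R_2+a)\sin^2\varphi\bigr)$, and define $\omega$ and $x$ by
\[
 \frac\pi{2\omega}=\int_{\varphi_1}^{\varphi_2}\sqrt M\,d\varphi,\qquad
 \frac1\omega\int_{-1}^x\sqrt{1-s^2}\,ds=\int_{\varphi_1}^{\varphi}\sqrt M\,d\varphi.
\]
The function $M$ has simple zeros at both ends. So the integrals measured from either end are the $3/2$-th powers of smooth local coordinates. Hence $x$ is a smooth coordinate up to the boundary, and depends smoothly on $a$. We extend it slightly beyond the boundary. On the annulus, $W_{u+a}$ is proportional to $\omega^2d\theta^2-m\,dx^2$, as required.

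\emph{The Diophantine condition.} On the annulus, $\partial_aM=(R_1-R_2)/\bigl((R_2+a)^2\sin^2\varphi\bigr)<0$. So $d\omega/da>0$. The invariant $c$ is smooth in $a$. Consider a compact interval of admissible values of $a$, and a large $n$. Only $O(n)$ integers $l$ can make a number in \eqref{eq:div} smaller than $n^{-1/10}$ in absolute value. Each does so on a set of measure $O(n^{-21/10})$. By the Borel--Cantelli lemma, almost every $a$ is Diophantine.

\emph{Infinitesimal rigidity.} Suppose that it fails at $a$. By Proposition \ref{prop:red} and \eqref{eq:L}, there is a non-zero function $w_a$, orthogonal to the linear functions, with
\[
 D(w_a,u)+a(\Delta_{S^2}+2)w_a=0.
\]
The form $\mathcal B(w,w'):=\int(\nabla w\cdot\nabla w'-2ww')\,dS$ is Lorentzian on the orthogonal complement of the linear functions in $H^1(S^2)$. Since $D(\,\cdot\,,u)$ is symmetric, $\mathcal B(w_a,w_{a'})=0$ for $a\ne a'$. Normalize the $w_a$ in $H^1$, and suppose that there are uncountably many such $a$. By separability, all but countably many $w_a$ are limits of others, and hence are null for $\mathcal B$. Orthogonal null vectors of a Lorentzian form are proportional. But $w_a$ determines $a$, because $(\Delta_{S^2}+2)w_a\neq0$. This is a contradiction, so only countably many $a$ are excluded.
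\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
The set $\mathcal X$ is a continuous image of a Polish space, so it is universally measurable. In (1), almost every line through $0\in\R^k$ gives a curve as in Definition \ref{def:stable}. So the density along almost every line is one, and (1) follows from polar coordinates and dominated convergence.

For (2), fix such a curve, take $\epsilon=1$, and choose $\ell$ and a neighborhood $\mathcal V$ of $0$ accordingly. Suppose that all translates of $\mathcal X$ are null for a probability measure $\mathfrak m$. After translating, restricting and normalizing $\mathfrak m$, we may assume that $\mathfrak m(\mathcal V)=1$. By Fubini's theorem,
\[
 0=\int_{-\ell}^{\ell}\mathfrak m(\mathcal X-g_t)\,dt
 =\int\operatorname{meas}\{t\in[-\ell,\ell]\,;\,g_t+h\in\mathcal X\}\,d\mathfrak m(h)\ge\ell,
\]
which is impossible. For the last assertion, take a surface of type S from Example \ref{ex} to which Theorem \ref{thm:A} applies. All nearby maps are embeddings whose curvature changes sign.
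\end{proof}

\section{Remaining problems}\label{sec5}
The realizable metrics near an ovaloid form an open set. Our construction removes a dense set of parameters, and we do not know whether this is necessary.

\begin{question}
Does the set of realizable metrics on $S^2$ with sign-changing curvature have empty interior?
\end{question}

At a swallowtail, the asymptotic direction is tangent to the singular set, so Definition \ref{def:int} fails. The same happens at a cusp of the Gauss map.

\begin{question}
Can the first fundamental forms of closed wave fronts with swallowtails form a non-shy set of Kossowski metrics?
\end{question}

Finally, Kossowski's theorem belongs to the real analytic category.

\begin{question}
If the metrics $g_t+h$ are real analytic, are the surfaces constructed in Section \ref{sec4} real analytic?
\end{question}

\end{document}
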